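# The sharp Gårding inequality on stratified Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the stratified Lie groups on which operators with nonnegative operator-valued symbols satisfy the sharp Gårding inequality. They are the abelian groups and the Métivier groups, which include the Heisenberg groups. On every other group of step two, the best possible gain is exactly $5-\sqrt{17}$ derivatives instead of one.

## 1. Introduction

Let $G$ be a stratified Lie group with Lie algebra $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ and positive sub-Laplacian $\mathcal L$. Put $\Lambda=(1+\mathcal L)^{1/2}$ and $\|u\|_a=\|\Lambda^a u\|_{L^2}$. Let $S^m=S^m_{1,0}(G\times\widehat G)$ be the Fischer–Ruzhansky symbol classes [FR2], quantized by
$$\mathrm{Op}(\sigma)u(g)=\int_{\widehat G}\mathrm{Tr}\big(\pi(g)\sigma(g,\pi)\hat u(\pi)\big)\,d\pi .$$

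For groups with flat coadjoint orbits, Măntoiu and Ruzhansky [MR] showed that $\sigma(g,\pi)$ is the Weyl–Pedersen quantization of a scalar symbol on $G\times\mathfrak g^*$, restricted to the orbit of $\pi$. They proposed to put the symbol classes in a tractable scalar form and to apply this to concrete problems. We use this correspondence to settle the basic positivity problem of the calculus.

**Definition.** Let $0<\theta\le1$. The group $G$ *has gain $\theta$* if, for every $m\in\mathbb R$ and every $\sigma\in S^m$ with $\sigma(g,\pi)\ge0$, there is $C$ such that
$$\mathrm{Re}\langle \mathrm{Op}(\sigma)u,u\rangle\ge -C\|u\|^2_{(m-\theta)/2}\qquad(u\in\mathcal S(G)).\tag{1.1}$$
Gain $1$ is the *sharp Gårding inequality*.

**Previous results.** Gain $1$ is Hörmander's theorem on $\mathbb R^n$ [H, §18.1], and Ruzhansky and Turunen proved it on compact groups [RT]. On non-abelian graded groups, the available results need extra hypotheses.

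- Fischer and Ruzhansky [FR1] announced gain $1$ for symbols that commute with the spectral measure of a Rockland operator.
- Gårding inequalities for elliptic symbols are proved in [CDR], [BFF] and [FRR].
- Benedetto, Fermanian Kammerer and Fischer [BFF] also prove a semiclassical bound for nonnegative smoothing symbols.

For the subelliptic calculus of step $\kappa$ on a compact group, Cardona, Federico and Ruzhansky [CFR] obtain gain $1/\kappa$. They attribute the loss to the fact that symbols do not commute with the sub-Laplacian, and note the same obstacle on nilpotent groups. To my knowledge, the sharp inequality was undecided on every non-abelian stratified group, including the Heisenberg group.

**The result.** A *Métivier group* is a group of step two such that the form $\lambda([\cdot,\cdot])$ is nondegenerate on $\mathfrak g_1$ for every nonzero $\lambda\in\mathfrak g_2^*$.

> **Theorem.** Let $G$ be a stratified Lie group.
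>
> **(A)** The sharp Gårding inequality holds on $G$ if and only if $G$ is abelian or a Métivier group.
>
> **(B)** If $G$ has step two and is not a Métivier group, then $G$ has gain $\theta$ if and only if $\theta\le 5-\sqrt{17}=0.8768\ldots$

The condition in (A) says that every coadjoint orbit is a point or a flat $\ell+[\mathfrak g,\mathfrak g]^\perp$; see the proof of Lemma 5.1. So the sharp inequality holds on all Heisenberg and H-type groups, and fails on every group of step at least three. Part (B) applies, for example, to $\mathbb H^1\times\mathbb R$ and to the free step-two groups on at least three generators. We do not determine the optimal gain in step three or higher.

Sections 3 and 4 prove the inequalities. Section 5 constructs the counterexamples.

## 2. Symbols

From now on $G$ is non-abelian and is identified with $\mathfrak g$. Let $\delta_r$ be the dilations, $Q\ge4$ the homogeneous dimension, and $[\alpha]$ the homogeneous length of a multi-index. Let $\varrho$ denote a homogeneous norm on $\mathfrak g$ or $\mathfrak g^*$.

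By Plancherel's theorem, a symbol is a family of left-invariant operators $\sigma(g)u=u*\kappa_g$, and
$$\mathrm{Op}(\sigma)u(g)=\int u(gv^{-1})\kappa_g(v)\,dv .$$
It is nonnegative if each $\sigma(g)$ is nonnegative on $\mathcal S(G)$. Let $\Delta^\alpha\sigma$ have kernel $v^\alpha\kappa_g(v)$. Then $S^m$ is defined by
$$\sup_g\big\|\Lambda^{[\alpha]-m+a}\,X_g^\beta\Delta^\alpha\sigma(g)\,\Lambda^{-a}\big\|<\infty\qquad\text{for all }\alpha,\beta,a .$$
Put $\Psi^m=\mathrm{Op}(S^m)$. A symbol independent of $g$ is called *invariant* and is identified with its operator. It is called *Schwartz* if its kernel is a Schwartz function. We write $B=O(w)$ if $|\langle Bu,u\rangle|\le C\langle wu,u\rangle$.

We use the following facts from [FR2, Chapter 5]. All bounds are uniform on bounded sets of symbols.

- Symbols form a $*$-algebra filtered by order, with $\Lambda^a\in S^a$ and $X^\alpha\in S^{[\alpha]}$. For $\phi\in C_c^\infty(\mathbb R)$, the operators $\phi(\mathcal L/L)$, $L\geq1$, are Schwartz and form a bounded set in $S^0$.
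- If $\sigma\in S^m$ and $\tau\in S^{m'}$, then $\mathrm{Op}(\sigma)\mathrm{Op}(\tau)-\mathrm{Op}(\sigma\tau)\in\Psi^{m+m'-1}$. Also $\|\mathrm{Op}(\sigma)u\|_a\lesssim\|u\|_{a+m}$, so $\mathrm{Op}(\sigma)=O(\Lambda^m)$.
- If $\sigma\in S^m$ and $m>-Q$, then for $v\ne0$ and all $\alpha,\beta,N$,
$$|X_g^\beta\partial_v^\alpha\kappa_g(v)|\lesssim \varrho(v)^{-Q-m-[\alpha]}(1+\varrho(v))^{-N}.\tag{2.1}$$

Replacing $\sigma$ by $\Lambda^{-m/2}\sigma\Lambda^{-m/2}$ shows that it suffices to study (1.1) for $m=0$.

The next lemma identifies $S^m$ with scalar classes of Melin–Głowacki type [Gl]. Its proof is standard Littlewood–Paley theory.

**Lemma 2.1.** *Let $m\in\mathbb Z$.*

*(a) $\sigma\in S^m$ if and only if its scalar symbol $a(g,\zeta)=\int e^{-i\langle v,\zeta\rangle}\kappa_g(v)\,dv$ satisfies $|X_g^\beta\partial_\zeta^\alpha a|\lesssim(1+\varrho(\zeta))^{m-[\alpha]}$ for all $\alpha,\beta$.*

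*(b) For $m=-1,-2$, this holds if and only if $\kappa_g$ is a function satisfying (2.1).*

*Bounded sets correspond to bounded sets.*

*Proof.* We suppress the parameter $g$. Let $\Sigma^m$ be the class defined by the estimates in (a).

Let $\sigma\in\Sigma^m$. A dyadic partition in $\zeta$ gives $\sigma=\sum_{j\ge0}2^{jm}T_j$, where $T_j$ has kernel $2^{jQ}k_j\circ\delta_{2^j}$ and the $k_j$ are bounded in $\mathcal S$. For $j\ge1$, the Euclidean Fourier transform of $k_j$ vanishes on a fixed neighbourhood of $0$.

A function with this property is a sum of Euclidean derivatives of functions with the same property. Each $\partial_i$ is a sum of terms $X\circ P$, where $X\in\mathfrak g_1$ and $P$ is a differential operator with polynomial coefficients. Such $P$ do not enlarge Fourier supports. So for $j\geq1$ and any $N$, $k_j$ is a sum of products of $N$ left-invariant horizontal fields applied to a bounded family in $\mathcal S$. The same holds with right-invariant fields.

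Hence $(2^{-j}\Lambda)^NT_j$ and $T_j(2^{-j}\Lambda)^N$ are uniformly bounded for each even $N\in\mathbb Z$. If $E_p$ is the spectral projection of $\Lambda$ on $[2^p,2^{p+1})$, it follows that
$$\|E_pT_jE_q\|\lesssim2^{-N|p-j|-N|q-j|}\qquad\text{for all }N.$$
By Schur's test, $\Lambda^{a-m}\sigma\Lambda^{-a}$ is bounded. Since $\Delta^\alpha\Sigma^m\subset\Sigma^{m-[\alpha]}$, we get $\Sigma^m\subset S^m$.

If a function satisfies (2.1) with $-Q<m<0$, a dyadic partition in $v$ writes its Fourier transform as $\sum_{j\ge0}2^{jm}f_j\circ\delta_{2^{-j}}$, with $f_j$ bounded in $\mathcal S$. It therefore defines an element of $\Sigma^m$.

Now let $\sigma\in S^m$ with $m=-1,-2$. The restriction of $\kappa$ to $v\ne0$ defines an element of $\Sigma^m$. Its difference from $\sigma$ is a differential operator in $S^{-1}$, hence zero. This proves (b), and (a) for these two orders.

For larger $m$, write $\sigma=\Lambda^2(\Lambda^{-2}\sigma)$ and use induction, since horizontal fields map $\Sigma^m$ to $\Sigma^{m+1}$. For smaller $m$, use downward induction. If $\partial_i$ has weight $d_i$, then $\partial_i\kappa$ is the kernel of a symbol in $S^{m+d_i}$, so $|\zeta_ia|\lesssim(1+\varrho(\zeta))^{m+d_i}$. As $a$ is bounded, this gives $|a|\lesssim(1+\varrho(\zeta))^m$. Applying this bound to each $\Delta^\alpha\sigma$ gives the derivative estimates. ∎

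We also use the Weyl calculus $c\mapsto c^{\rm w}$ on $\mathbb R^{2n}\ni z$ [H, §§18.5–18.6]. Let $\Gamma^m$ be the class defined by $|\partial^\alpha c|\lesssim\langle z\rangle^{m-|\alpha|}$, and put $H=(|z|^2)^{\rm w}\ge1$. Then
$$b\#c-bc-\tfrac1{2i}\{b,c\}\in\Gamma^{m+m'-4}\qquad(b\in\Gamma^m,\ c\in\Gamma^{m'}).\tag{2.2}$$
If $c$ and all its derivatives are $O(\langle z\rangle^m)$, then $c^{\rm w}=O(H^{m/2})$.

## 3. Localization, and gain $5-\sqrt{17}$ in step two

In this section $0\le\sigma\in S^0$ and $A=\mathrm{Op}(\sigma)$. In step two we write $g=(x,t)\in\mathfrak g_1\times\mathfrak g_2$, with
$$(x,t)(x',t')=(x+x',\,t+t'+\tfrac12[x,x']).$$
Put $D=(D_k)=-i\partial_t$ and $Z=1+|D|^2$. The $D_k$ commute with all invariant symbols, and $Z\lesssim\Lambda^4$.

### 3.1. Localization in space

Fix a real even $\varphi\in\mathcal S(G)$ with $\|\varphi\|_{L^2}=1$. In step two, take $\varphi=\varphi_1(x)\varphi_2(t)$ with $\varphi_1$ and $\hat\varphi_2$ supported in the unit balls. For $0<r\le1$ and $q\in G$, put
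$$\varphi_q(g)=r^{-Q/2}\varphi(\delta_{1/r}(q^{-1}g)).$$

We freeze the symbol at $q$ in two ways:
$$\sigma^{1,q}(g)=\sigma(q),\qquad \sigma^{2,q}(q\cdot(x,t))=\chi(x)\,\sigma(q\cdot(x,0)).$$
The second is used only in step two, with $0\le\chi\in C_c^\infty$ equal to $1$ on the unit ball. Both families are nonnegative and bounded in $S^0$, and $\sigma^{2,q}$ does not depend on $t$. The first gives the Wick quantization used in [BFF].

**Lemma 3.1.** *For $k=1,2$, uniformly in $r$,*
$$\int\varphi_q\,\mathrm{Op}(\sigma^{k,q})\,\varphi_q\,dq=A+O\big(r^{2k}+\Lambda^{-1}+r^{-2}\Lambda^{-2}\big).$$
*Moreover,*
$$\int\|\varphi_qu\|_{-1/2}^2\,dq\lesssim\|u\|_{-1/2}^2,\qquad\int\|\varphi_qu\|_1^2\,dq\lesssim\|u\|_1^2+r^{-2}\|u\|^2.\tag{3.1}$$

*Proof.* Put $p_1w=w$ and $p_2(x,t)=(0,t)$. The integral has kernel
$$\int\varphi(w)\,\varphi(w\,\delta_{1/r}v^{-1})\,\kappa_{g(\delta_rp_kw)^{-1}}(v)\,dw .$$
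Write $\varphi(wv^{-1})=\varphi(w)+F_w(v)$ and $\kappa_{g(\delta_rp_kw)^{-1}}=\kappa_g+\kappa'_{g,w}$, and put $F=\int\varphi(w)F_w\,dw$. The kernel becomes
$$\kappa_g+\int\varphi(w)^2\kappa'_{g,w}\,dw+(F\circ\delta_{1/r})\kappa_g+\int\varphi(w)(F_w\circ\delta_{1/r})\kappa'_{g,w}\,dw .$$
Since $\varphi^2$ is even, the second term is an average of second differences of step $O(r^k)$. It is $O(r^{2k})$ in $S^0$.

The last two terms are functions, because $F$ and $F_w$ vanish at $0$ and each $v_i\kappa_g$ is a function by Lemma 2.1(b). The function $1+F$ is Schwartz and even, so $|\partial^\alpha F|\lesssim\varrho^{2-[\alpha]}$. By (2.1) and Lemma 2.1(b), the third term is $O(r^{-2})$ in $S^{-2}$.

Similarly, $|\partial^\alpha F_w|\lesssim\varrho^{1-[\alpha]}$ and $\kappa'_{g,w}$ is $O(r)$ in $S^0$, with constants growing polynomially in $w$. So the fourth term is bounded in $S^{-1}$.

The kernel of $\int\varphi_q\Lambda^{-1}\varphi_q\,dq$ is that of $\Lambda^{-1}$ multiplied by $(1+F)\circ\delta_{1/r}$. It is bounded in $S^{-1}$, which proves the first bound in (3.1). The second follows from the Leibniz rule. ∎

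For $k=1$ the integral is nonnegative. Thus, on every stratified group,
$$\mathrm{Re}\,A\ge-C\big(r^2+\Lambda^{-1}+r^{-2}\Lambda^{-2}\big)\qquad(0<r\le1).\tag{3.2}$$

### 3.2. Localization in frequency

One would like to choose $r$ separately on each dyadic piece of the spectrum of $\Lambda$. But cutting into such pieces produces commutators of the same order as $A$. We cut with respect to a larger weight instead.

Let $G$ have step two, fix $0<\theta\le1$, and put
$$\gamma=\frac2{4-\theta},\qquad W=\Lambda^2+Z^\gamma,\qquad P_\nu=p(\log W-\nu).$$
Here $p\in C_c^\infty((-1,1))$ is real and $\int p^2=1$, so $\int P_\nu^2\,d\nu=1$. The following is a localization formula of IMS type.

**Lemma 3.2.** $\displaystyle\int P_\nu AP_\nu\,d\nu=A+O(\Lambda^{-\theta})$.

*Proof.* Compress all operators to a spectral subspace $\{\Lambda\le R_0\}$, where they are bounded. All estimates below are independent of $R_0$.

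For $T$ positive and invertible and $f\in\mathcal S(\mathbb R)$, put
$$\mathcal M_{f,T}B=\frac1{2\pi}\int\hat f(s)T^{is}BT^{-is}\,ds.$$
If $T$ has finite spectrum, this multiplies the block of $B$ between eigenvalues $\tau,\tau'$ by $f(\log(\tau/\tau'))$. Comparing blocks, and then approximating in norm, gives
$$\int P_\nu AP_\nu\,d\nu-A=\mathcal M_{f_1,W}\big(W^{-1}[W,[W,A]]W^{-1}\big),$$
$$[Z^\gamma,B]=\mathcal M_{f_2,Z}\big(Z^{(\gamma-1)/2}[Z,B]Z^{(\gamma-1)/2}\big),$$
with the Schwartz functions
$$f_1(d)=\frac{\int p(\nu)p(\nu+d)\,d\nu-1}{4\sinh^2(d/2)},\qquad f_2(d)=\frac{\sinh(\gamma d/2)}{\sinh(d/2)}.$$

Put $\mathcal D_1B=W^{-1/2}[\mathcal L,B]W^{-1/2}$ and $\mathcal D_2B=W^{-1/2}[Z^\gamma,B]W^{-1/2}$. These operations commute with each other and with $[D_k,\cdot\,]$. Since $W^{is}$ commutes with $\Lambda$, it suffices to prove $(\mathcal D_1+\mathcal D_2)^2A=O(\Lambda^{-\theta})$.

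Say that $B$ has order $m$ if $\Lambda^{a-m}B\Lambda^{-a}$ is bounded for every $a$. We have $[Z,B]=\sum_k(D_k[D_k,B]+[D_k,B]D_k)$, and
$$|D_k|Z^{(\gamma-1)/2}W^{-1/2}\le1,\qquad Z^{(\gamma-1)/2}W^{-1/2}\le\Lambda^{-1}.$$
So $\mathcal D_2B$ has order $-1$ whenever all $[D_k,B]$ have order $0$. Now $[D_k,\Psi^0]\subset\Psi^0$, and both $\mathcal D_1$ and $\mathcal D_2$ map $\Psi^0$ to operators of order $0$. Hence $\mathcal D_2\mathcal D_1A$ and $\mathcal D_2^2A$ are $O(\Lambda^{-1})$.

It remains to treat $\mathcal D_1^2A$. Let $X\in\mathfrak g_1$, and let $\tilde X$ be the corresponding right-invariant field. If $\tau\in S^m$ has kernel $\kappa$, then $[X,\tau(g)]$ has kernel $(X-\tilde X)\kappa_g$. At $(x,t)$, the field $X-\tilde X$ is the derivative in the central direction $[x,X]$. Thus $[X,\tau]\in\sum_kD_kS^{m-1}$, and so $[\mathcal L,\tau]\in\sum_kD_kS^m$. Applying this twice and quantizing gives
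$$[\mathcal L,[\mathcal L,A]]\in\sum_{k,l}D_k\Psi^0D_l+\Psi^3 .$$
Finally, $W^{-1}\le\Lambda^{-2}$ and
$$|D_k|W^{-1}\le W^{1/(2\gamma)-1}=W^{-\theta/4}\le\Lambda^{-\theta/2}.$$
Hence $\mathcal D_1^2A=O(\Lambda^{-\theta})$. ∎

We have $\int\|P_\nu u\|_{-\theta/2}^2\,d\nu=\|u\|^2_{-\theta/2}$. So it suffices to prove (1.1), with $m=0$ and uniformly in $R$, for $u$ in the spectral subspace
$$R^2/e\le W\le eR^2.\tag{3.3}$$
For bounded $R$ this follows from the boundedness of $A$, so we take $R$ large. Since $\Lambda^2\le W\lesssim\Lambda^{4\gamma}$, on this subspace
$$R^{1-\theta/4}\lesssim\Lambda\lesssim R.\tag{3.4}$$

**Proof of the inequality in (B).** Apply (3.2) with $r=R^{-\theta/2}$. By (3.4), $r^2\lesssim\Lambda^{-\theta}$. Also $r^{-2}\Lambda^{-2}\lesssim\Lambda^{-\theta}$, provided that $\theta\le(2-\theta)(1-\theta/4)$. This condition reads $\theta^2-10\theta+8\ge0$, that is, $\theta\le5-\sqrt{17}$. ∎

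## 4. Métivier groups

The main step is an inequality on a single flat orbit.

**Lemma 4.1.** *Let $c(s,z)$, for $s,z\in\mathbb R^{2n}$, satisfy $|\partial_s^\beta\partial_z^\alpha c|\le C_{\alpha\beta}\langle z\rangle^{-|\alpha|}$. Suppose that $c(s,\cdot)^{\rm w}\ge0$ for every $s$. Then, for $0<h\le\frac12$,*
$$c(hz,z)^{\rm w}\ge-C\big(hH^{-1/2}+h^2H\big),$$
*where $C$ depends only on $n$ and the $C_{\alpha\beta}$.*

*Proof.* We construct a probability distribution of points $s$, depending smoothly on $z$, with mean $hz$. For $|z|\ll h^{-1/3}$, almost all of its mass stays at $s=0$.

Choose $0\le\phi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\phi(2^{-j}\tau)^2=1$ for $\tau>0$. Put $\phi_j(z)=\phi(2^{-j}\langle z\rangle)$ for $j\ge0$. Let $J$ be the largest integer with $h8^J\le\frac12$. Put $m_j=h8^j$ for $j\le J$, and $m_j=1$ for $j>J$. Then $m_j\le2h8^j$ for all $j$.

For $\iota=(j,k,\pm)$ with $1\le k\le2n$, and with $e_k$ the standard basis, define
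$$B_\iota=\Big(\frac{m_j}{12n}\Big)^{1/2}\phi_j\,(3\pm2^{-j}z_k)^{1/2},\qquad s_\iota=\pm\frac{6nh2^j}{m_j}\,e_k .$$
Add one more index $\iota=0$, with $s_0=0$ and $B_0=\big(\sum_{j\le J}(1-m_j)\phi_j^2\big)^{1/2}$. Then
$$\sum_\iota B_\iota^2=1,\qquad\sum_\iota B_\iota^2s_\iota=hz.\tag{4.1}$$
The operator $\sum_\iota B_\iota^{\rm w}c(s_\iota,\cdot)^{\rm w}B_\iota^{\rm w}$ is nonnegative. We compare its symbol with $c(hz,z)$.

Write $c_\iota=c(s_\iota,\cdot)$. For $\iota=(j,k,\pm)$ and any $l$, the symbol $B_\iota$ is $O(h^{1/2}2^{j(3/2-l)})$ in $\Gamma^l$. The Poisson brackets from (2.2) cancel in $B_\iota\#c_\iota\#B_\iota$. Taking $l=1,2$ therefore gives
$$\big|\partial^\alpha(B_\iota\#c_\iota\#B_\iota-B_\iota^2c_\iota)\big|\lesssim h\langle z\rangle^{-1-|\alpha|}\min\big(2^j/\langle z\rangle,\ \langle z\rangle/2^j\big).$$
The sum of these errors is $O(h)$ in $\Gamma^{-1}$.

Next consider $\iota=0$. On $\{\langle z\rangle\le2^J\}$ we have $B_0^2=1-\sum m_j\phi_j^2\ge\frac12$. On a neighbourhood of $\{\langle z\rangle\ge2^J\}$ we have $B_0=(1-m_J)^{1/2}\phi_J$ and $h\langle z\rangle^3\gtrsim1$. Hence $B'=B_0-1$ is bounded in $\Gamma^0$ and is $O(h)$ in $\Gamma^3$. Expanding $(1+B')\#c_0\#(1+B')$ by (2.2) shows that it differs from $B_0^2c_0$ by $O(h)$ in $\Gamma^{-1}$.

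By Taylor's formula in $s$ and (4.1),
$$\sum_\iota B_\iota^2c_\iota=c(0,z)+hz\cdot\partial_sc(0,z)+\sum_\iota B_\iota^2|s_\iota|^2\,\tilde c_\iota,$$
with $\tilde c_\iota$ bounded in $\Gamma^0$. The quantity $m_j|s_\iota|^2$ is $O(h2^{-j})$ for $j\le J$ and $O(h^24^j)$ for $j>J$. So the last sum is $O(h)$ in $\Gamma^{-1}$ plus $O(h^2)$ in $\Gamma^2$.

Finally, $c(hz,z)-c(0,z)-hz\cdot\partial_sc(0,z)$ is $O(h^2\langle z\rangle^2)$, with all its derivatives. The quantizations of all these errors are $O(hH^{-1/2}+h^2H)$. ∎

**Proposition 4.2.** *Let $G$ be a Métivier group, and let $0\le\sigma\in S^0$ be independent of $t$. Then*
$$\mathrm{Re}\,\mathrm{Op}(\sigma)\ge-C(\Lambda^{-1}+\Lambda^2Z^{-1}),$$
*uniformly for $\sigma$ in bounded sets.*

*Proof.* Write $v=(v',v'')\in\mathfrak g_1\times\mathfrak g_2$, and replace the kernel $\kappa_x(v)$ by $\kappa_{x-v'/2}(v)$. The difference is
$$-\frac12\int_0^1v'\cdot(\partial_x\kappa)_{x-\tau v'/2}(v)\,d\tau.$$
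By Lemma 2.1(b), it defines an element of $\Psi^{-1}$.

Take the Fourier transform in $t$, and define $J_\lambda$ by $\langle J_\lambda x,x'\rangle=\lambda([x,x'])$. At frequency $\lambda$, the new operator acts on $L^2(\mathfrak g_1)$ with Weyl symbol
$$a\big(x,\ \xi+\tfrac12J_\lambda x,\ \lambda\big),$$
where $a$ is the scalar symbol of $\sigma$. The frequencies $|\lambda|\le4$ are harmless, since the operator is bounded and $\Lambda^2Z^{-1}\gtrsim1$ there. For $|\lambda|>4$, put $h=|\lambda|^{-1/2}$.

The variables $\zeta^\pm=\xi\pm\frac12J_\lambda x$ satisfy
$$\{\zeta^+_i,\zeta^-_j\}=0,\qquad\{\zeta_i^\pm,\zeta_j^\pm\}=\mp(J_\lambda)_{ij}.$$
By the Métivier condition, $h^2J_\lambda$ lies in a compact set of invertible skew matrices. So there are symplectic coordinates $(z,z')\in\mathbb R^{2n}\times\mathbb R^{2n}$, with $2n=\dim\mathfrak g_1$, such that
$$\zeta^+=h^{-1}Ez,\qquad\zeta^-=h^{-1}E'z',\qquad x=J_\lambda^{-1}(\zeta^+-\zeta^-)=hF(z+F'z').$$
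The matrices $E,E',F,F'$ and their inverses are uniformly bounded. These are the cyclotron and guiding-centre coordinates of a constant magnetic field.

By metaplectic covariance, the fibre operator is unitarily equivalent to the Weyl quantization of
$$c(hz+hF'z',z),\qquad\text{where }c(s,z)=a(Fs,h^{-1}Ez,\lambda).$$
By Lemma 2.1(a), $c$ satisfies the estimates of Lemma 4.1 uniformly in $\lambda$. The same computation, applied to the nonnegative invariant symbol $\sigma(Fs)$, shows that $c(s,\cdot)^{\rm w}\ge0$.

Convolve the symbol in $z'$ with $\pi^{-n}e^{-|z'|^2}$. This changes it by $O(h^2)$ in $C_b^\infty$, and so changes the operator by $O(h^2)$. The result is
$$(2\pi)^{-n}\int c(hz+hF'z',z)^{\rm w}\otimes\Pi_{z'}\,dz'.$$
Here the quantization is in $z$ only, and the $\Pi_{z'}$ are the coherent-state projections, which satisfy $(2\pi)^{-n}\int\Pi_{z'}\,dz'=1$.

Applying Lemma 4.1 for each $z'$ gives the lower bound $-C(hH^{-1/2}+h^2H)$. On this fibre $\Lambda^2=1+h^{-2}(|Ez|^2)^{\rm w}$, which is comparable to $h^{-2}H$ as a quadratic form. Hence $h^2H\lesssim\Lambda^2Z^{-1}$, and $hH^{-1/2}\lesssim\Lambda^{-1}$ by operator monotonicity. ∎

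**Proof of the inequality in (A).** The abelian case is Hörmander's theorem. For a Métivier group, take $\theta=1$ in §3.2, so that $\gamma=2/3$. Let $u$ satisfy (3.3). Then $R^{3/4}\lesssim\Lambda\lesssim R$ on its spectral support.

Choose smooth real $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_2=0$ near $0$ and $\chi_2=1$ for $|\lambda|\ge\frac1{10}$. Put $u_i=\chi_i(R^{-3/2}D)u$. The commutators $[D_k,A]$ are bounded, so Fourier inversion gives $\|[\chi_i(R^{-3/2}D),A]\|\lesssim R^{-3/2}$. It therefore suffices to treat $u_1$ and $u_2$ separately.

On the spectral support of $u_1$ we have $Z^{2/3}\le R^2/10$, so $\Lambda\approx R$. Inequality (3.2) with $r=R^{-1/2}$ gives the required bound.

For $u_2$, use Lemma 3.1 with $k=2$ and $r=R^{-1/4}$. Its error $R^{-1}+\Lambda^{-1}+R^{1/2}\Lambda^{-2}$ is $O(\Lambda^{-1})$ on the spectral support of $u_2$.

Multiplication by $\varphi_q$ shifts central frequencies by at most $r^{-2}=R^{1/2}$. So $Z\gtrsim R^3$ on the spectral support of $\varphi_qu_2$. Proposition 4.2, applied to $\sigma^{2,q}$, and (3.1) now give
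$$\mathrm{Re}\langle Au_2,u_2\rangle\ge-C\|u_2\|_{-1/2}^2-C\int\big(\|\varphi_qu_2\|^2_{-1/2}+R^{-3}\|\varphi_qu_2\|_1^2\big)\,dq\ge-C'\|u_2\|_{-1/2}^2.\qquad∎$$

## 5. Counterexamples

In this section $G$ is neither abelian nor a Métivier group. As in Brummelhuis's counterexample to the Fefferman–Phong inequality for systems [Br], we use a matrix-valued symbol that is nonnegative while its quantization is not. We place its components at very different frequencies inside one representation.

For an invariant symbol $T$ with kernel $\kappa$, write $\pi(T)=\int\kappa(v)\pi(v)^*\,dv$ on smooth vectors. For irreducible $\pi$ we use two standard facts.

- The representation $\pi$ maps $C^*(G)$ onto the compact operators [CG]. In particular $\pi(\mathcal L)$ has compact resolvent, and it is strictly positive when $\pi$ is nontrivial.
- For smooth vectors $e,e'$, there is a Schwartz $b$ with $\pi(b)=\langle\cdot,e'\rangle e$ [Ho, Theorem 3.4].

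### 5.1. A family of representations

**Lemma 5.1.** *There are an infinite-dimensional irreducible representation $\pi$, a nonzero homomorphism $x:G\to\mathbb R$, and a symmetric invariant differential operator $\Xi$ such that the representations $\pi_\xi=e^{i\xi x}\pi$ satisfy $\pi_\xi(\Xi)=\xi$ for all $\xi\in\mathbb R$.*

*Proof.* In both cases below, $\ell$ is extended by zero to the other layers, $\pi$ is its Kirillov representation, and $x$ is a linear form on $\mathfrak g_1$ with $x(Y)=1$.

*Case 1.* Suppose there are nonzero $\ell\in\mathfrak g_2^*$ and $Y\in\mathfrak g_1$ with $\ell([Y,\mathfrak g_1])=0$. Then $\pi(Y)=0$, and we take $\Xi=-iY$. This case always occurs in step two.

*Case 2.* Otherwise $\mathfrak g_3\ne0$, and $\mathrm{ad}\,X:\mathfrak g_1\to\mathfrak g_2$ is onto for every nonzero $X\in\mathfrak g_1$. Hence $\dim\mathfrak g_2<\dim\mathfrak g_1$.

Take $0\ne\ell\in\mathfrak g_3^*$. Let $\mathfrak k_1\subset\mathfrak g_1$ and $\mathfrak k_2\subset\mathfrak g_2$ be the kernels of the pairing $\ell([\cdot,\cdot])$ between $\mathfrak g_1$ and $\mathfrak g_2$. By the dimension count, there is a nonzero $Y\in\mathfrak k_1$. Choose dual bases $Y_j$ of $\mathfrak g_1$ modulo $\mathfrak k_1$ and $U_j$ of $\mathfrak g_2$ modulo $\mathfrak k_2$.

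The ideal $\mathfrak k_2+(\mathfrak g_3\cap\ker\ell)+\mathfrak g_4+\cdots$ lies in $\ker\ell$. So $\pi$ vanishes on it, and $\pi=i\ell$ on $\mathfrak g_3$. By the Jacobi identity, the form $c(X,X')=\ell([X,[X',Y]])$ on $\mathfrak g_1$ is symmetric. It vanishes if either argument lies in $\mathfrak k_1$. For $X\in\mathfrak g_1$ we have
$$\pi([X,Y])=\sum_jc(Y_j,X)\pi(U_j),\qquad\pi([Y_j,U_k])=i\delta_{jk}.$$

Put
$$\Xi_0=-iY+\tfrac12\sum_{j,k}c(Y_j,Y_k)U_jU_k .$$
These relations show that $\pi(\Xi_0)$ commutes with each $\pi(Y_j)$ and with $\pi(\mathfrak k_1)$. It therefore commutes with $\pi(\mathfrak g)$ and $\pi(G)$. By Schur's lemma it is a real scalar. Subtract this scalar from $\Xi_0$ to obtain $\Xi$. ∎

Let $\mathcal H$ be the space of $\pi$, and put $\Lambda_\pi=\pi(\Lambda)$. On $L^2(\mathbb R;\mathcal H)$ define
$$\Pi(g)u(x)=\pi(g)u(x+x(g)).$$
After Fourier transformation in $x$, $\Pi$ becomes $\int^\oplus\pi_\xi\,d\xi$. In particular $\Pi(\Xi)=-i\partial_x$.

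**Lemma 5.2.** *Suppose that $G$ has gain $\theta$. Consider a family of nonnegative symbols*
$$\sigma(g)=T_0+\sum_\pm s_\pm(hx(g))\,T_\pm,\qquad0<h\le1,$$
*where the invariant symbols $T_0,T_\pm$ are bounded in $S^0$ and the $s_\pm$ are bounded in $C_b^\infty(\mathbb R)$. There are $C,\xi_0>0$ such that, throughout the family,*
$$\mathrm{Re}\Big\langle\Big(\Pi(T_0)+\sum_\pm s_\pm(hx)\Pi(T_\pm)\Big)u,u\Big\rangle\ge-Ch^\theta\|\Lambda_\pi^{-\theta/2}u\|^2$$
*for all $u\in\mathcal S(\mathbb R)\otimes\mathcal H^\infty$ with $\hat u$ supported in $[-\xi_0,\xi_0]$.*

*Proof.* First, the constant in (1.1) is uniform on bounded sets of nonnegative symbols in $S^0$. Otherwise there are a bounded sequence $\sigma_k\ge0$ and $u_k\in C_c^\infty$ violating (1.1) with $C=k$. The value $\langle \mathrm{Op}(\sigma_k)u_k,u_k\rangle$ depends only on $\sigma_k(g)$ for $g\in\operatorname{supp}u_k$. Multiply $\sigma_k$ by a nonnegative compactly supported cutoff that equals $1$ there and has left-invariant derivatives bounded uniformly in $k$. Left-translate these symbols so that their supports are disjoint and locally finite. Their sum is a nonnegative symbol in $S^0$ that violates (1.1) for every $C$.

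Next, conjugate by a dilation. This replaces $s_\pm(hx)$ by $s_\pm(x)$, and the scalar symbol $a$ of each $T$ by $a\circ\delta_h$. By Lemma 2.1(a), the resulting family is bounded in $S^0$. Undoing the dilation gives
$$\mathrm{Re}\,\mathrm{Op}(\sigma)\ge-Ch^\theta(h^2+\mathcal L)^{-\theta/2}.\tag{5.1}$$
This extends to $\mathcal H$-valued functions on $G$.

Let $G_0=\ker x$, and write $g=g_0\exp(xY)$ and $dg=dg_0\,dx$. Choose a real $\omega\in C_c^\infty(G)$ with $\int_{G_0}\omega^2=1$, and put
$$I_Nu(g)=N^{-(Q-1)/2}\,\omega(\delta_{1/N}g)\,\pi(g)u(x(g)).$$
The maps $I_N:L^2(\mathbb R;\mathcal H)\to L^2(G;\mathcal H)$ are uniformly bounded. For bounded $s$ and $v\in G$, rescaling $g_0$ and dominated convergence give
$$\langle s(x)(I_Nu)(\cdot\,v),I_Nu'\rangle\to\langle s\,\Pi(v)u,u'\rangle\qquad(N\to\infty).$$
Also $\Lambda^2I_Nu-I_N\Pi(\Lambda^2)u\to0$ in $L^2$. Each invariant operator in (5.1) has the form $T'\Lambda^2$, where $T'$ has an integrable kernel. Testing (5.1) on $I_Nu$ therefore gives the same inequality in the representation $\Pi$.

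Finally, for small $\xi$,
$$\pi_\xi(\mathcal L)\ge\tfrac12\pi(\mathcal L)-C\xi^2\gtrsim\Lambda_\pi^2.$$
Operator monotonicity gives $(h^2+\pi_\xi(\mathcal L))^{-\theta/2}\lesssim\Lambda_\pi^{-\theta}$. ∎

### 5.2. A nonnegative symbol

Fix a small $\eta>0$. Choose $f\in\mathcal S(\mathbb R)$ with $\hat f\in C_c^\infty$, $\|f\|=1$ and $\|xf\|<\eta$. For $r\ge1$ and integers $|j|\le M$, define
$$\hat f_j(\xi)=r^{1/2}\Big(\frac{2M-ir\xi}{2M+ir\xi}\Big)^j\hat f(r\xi).$$
For $r=1$, we have $f_{\pm M}\to f(\cdot\mp1)$ in $\mathcal S$ as $M\to\infty$. So we may fix $M=M(\eta)$ such that, for all $r$,
$$\|f_j\|=1,\qquad\|(x\mp r)f_{\pm M}\|\le\eta r,\qquad f_j-f_{j-1}+\frac r{2M}\partial_x(f_j+f_{j-1})=0.\tag{5.2}$$

Suppose we are given:

- numbers $0<h\le1/r$ and $0<\mu\le1$;
- Schwartz operators $P_\pm$ and $b_j$, for $|j|\le M$;
- nonnegative invariant symbols $E_\pm,V_\pm\in S^0$ such that
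$$\mu P_\pm^*P_\pm\le C_0\big(E_\pm+(hr)^2V_\pm\big).\tag{5.3}$$

Put $A=r\sqrt\mu$ and $F_j=A^{-1}b_j$. Define
$$d_j=F_j-F_{j-1}+\frac{ir}{2M}\Xi(F_j+F_{j-1}),$$
$$\mathcal C=\sum_\pm(F_{\pm M}-P_\pm)^*(F_{\pm M}-P_\pm)+2M\sum_{j=1-M}^Md_j^*d_j,$$
$$\sigma(g)=4C_0\sum_\pm\Big(E_\pm+\tanh^2\!\big(h(x(g)\mp r)\big)V_\pm\Big)+6\mu\,\mathcal C-\mu P_+^*P_+ .$$

**This symbol is nonnegative.** Let $v\in\mathcal S(G)$. Since $\Xi$ is symmetric,
$$\mathrm{Re}\langle d_jv,(F_j+F_{j-1})v\rangle=\|F_jv\|^2-\|F_{j-1}v\|^2 .$$
So $\big|\|F_jv\|-\|F_{j-1}v\|\big|\le\|d_jv\|$. Summing over $j$ and using Cauchy–Schwarz gives $(\|P_+v\|-\|P_-v\|)^2\le3\langle\mathcal Cv,v\rangle$. Hence
$$\|P_+v\|^2\le2\min_\pm\|P_\pm v\|^2+6\langle\mathcal Cv,v\rangle.$$
For each $g$, one of the two signs satisfies $|x(g)\mp r|\ge r$. For that sign the $\tanh^2$ factor is at least $(hr)^2/2$. Now (5.3) gives $\sigma(g)\ge0$.

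Suppose that $G$ has gain $\theta$. Let the data vary with $\eta,M,C_0$ fixed. Assume that $E_\pm$, $V_\pm$ and $\sqrt\mu P_\pm$ stay bounded in $S^0$, and that the kernels of the $b_j$ stay bounded in $\mathcal S$. Since $\sqrt\mu F_j=b_j/r$, the symbol $\mu\mathcal C$ is then bounded in $S^0$. Lemma 5.2 gives
$$\mu\|\Pi(P_+)u\|^2\le4C_0\,\mathcal E(u)+6\mu\langle\Pi(\mathcal C)u,u\rangle+Ch^\theta\|\Lambda_\pi^{-\theta/2}u\|^2,\tag{5.4}$$
where
$$\mathcal E(u)=\sum_\pm\mathrm{Re}\big\langle\big(\Pi(E_\pm)+\tanh^2(h(x\mp r))\,\Pi(V_\pm)\big)u,u\big\rangle .$$

We shall choose $u$ so that, for a unit vector $e\in\mathcal H$,
$$\Pi(F_j)u=f_j\otimes e,\qquad\Pi(P_\pm)u=f_{\pm M}\otimes e,\tag{5.5}$$
exactly or approximately. By (5.2), the term with $\mathcal C$ then vanishes. At the same time $\mathcal E(u)$ will be small, because each $f_{\pm M}$ is concentrated near the zero $x=\pm r$ of its own potential.

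### 5.3. Failure of the sharp inequality

Suppose that $G$ has gain $1$. Choose orthonormal eigenvectors $e_j$ of $\pi(\mathcal L)$, for $|j|\le M$, and put $e=e_0$. Choose Schwartz $b_j$ with $\pi(b_j)=\langle\cdot,e_j\rangle e$. We take $e_0$ and $b_0$ independent of $\eta$.

Fix $A\in(0,1)$. Choose unit eigenvectors $w_\pm$ whose eigenvalues satisfy $L_+\ge A^{-4}$ and $L_->2L_+$. We also require $L_+$ to exceed twice the eigenvalue of every $e_j$.

Put $\psi_\pm=\phi(\mathcal L/L_\pm)$, for a fixed real $\phi\in C_c^\infty((\frac12,2))$ with $\phi(1)=1$. These symbols are bounded in $S^0$ independently of $A$. The operator $\pi(\psi_\pm)$ fixes $w_\pm$ and annihilates $w_\mp$ and all $e_j$.

Since $\pi$ maps $C^*(G)$ onto the compact operators, there are Schwartz $b'_\pm$ with operator norm at most $2$ and $\langle\pi(b'_\pm)w_\pm,e\rangle=1$. Put
$$P_\pm=b_0b'_\pm\psi_\pm,\qquad E_\pm=0,\qquad V_\pm=\psi_\pm^2,\qquad r=(A/h)^{1/2},\qquad\mu=(hr)^2=Ah .$$
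Then $A=r\sqrt\mu$, and (5.3) holds with $C_0=4\|b_0\|^2$. We take $\eta$ so small that $8C_0\eta^2\le\frac14$. Let
$$u=\sum_\pm f_{\pm M}\otimes w_\pm+A\sum_jf_j\otimes e_j .$$

Let $h\to0$ with $A$ fixed. Then $\hat u$ is supported in $|\xi|\lesssim1/r\to0$, and $\|\pi_\xi(T)-\pi(T)\|=O(|\xi|)$ for each Schwartz $T$. So (5.5) holds up to $o(1)$ in $L^2$, and $\Pi(V_\pm)u=f_{\pm M}\otimes w_\pm+o(1)$.

On this Fourier support $r\Pi(\Xi)$ is bounded. Also $\|\tanh^2(h(x\mp r))u\|=O(\mu)$. By (5.2),
$$\|\Pi(P_+)u\|^2=1+o(1),\qquad\langle\Pi(\mathcal C)u,u\rangle=o(1),\qquad\mathcal E(u)\le(2\eta^2+o(1))\mu .$$
Moreover, $\sqrt\mu P_\pm\to0$ in $S^0$, and
$$\|\Lambda_\pi^{-1/2}u\|^2\le2L_+^{-1/2}+(2M+1)A^2\lesssim A^2.$$

Now let $A\to0$ along a sequence. For each $A$, choose $h$ so small that the $o(1)$ terms tend to zero along the sequence, and so that $\sqrt\mu P_\pm\to0$ in the Fréchet space $S^0$. Then (5.4) applies with a single constant. It gives $\frac12Ah\le ChA^2$, which is false for small $A$. This completes the proof of (A). ∎

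### 5.4. Optimality in step two

Let $G$ have step two and gain $\theta$. We are in Case 1 of Lemma 5.1. Write $\mathfrak g_1=\mathfrak v\oplus\mathfrak r$, where $\mathfrak r$ is the radical of $\ell([\cdot,\cdot])$, and take $x$ to vanish on $\mathfrak v$.

Realize $\pi$ as the Schrödinger representation on $L^2(\mathbb R^n_y)$, with $2n=\dim\mathfrak v$. Choose $X_\pm\in\mathfrak v$ with $\pi(X_+)=\partial_{y_1}$ and $\pi(X_-)=iy_1$.

Suppose $T$ has scalar symbol $a(z,\zeta_0,\lambda)$ on $\mathfrak v^*\times\mathfrak r^*\times\mathfrak g_2^*$. Then, as in [MR],
$$\pi_\xi(T)=a(\cdot,\xi x,\ell)^{\rm w}.$$
In particular $\Lambda_\pi^{-1}$ has its Weyl symbol in $\Gamma^{-1}$.

Conversely, let $c\in\Gamma^m$ with $m\in\mathbb Z$. Fix $\chi\in C_c^\infty$ equal to $1$ on a large ball. By Lemma 2.1(a), the scalar symbol
$$c(z)\,\chi\big(\zeta_0/\langle z\rangle,\ \lambda/\langle z\rangle^2\big)$$
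defines $T\in S^m$, and $\pi_\xi(T)=c^{\rm w}$ for $|\xi|\le1$. We call $T$ the *lift* of $c^{\rm w}$. Lifting is continuous and preserves Schwartz functions.

**Two squeezed states.** Let $e=e'(y_1)e''(y_2,\dots,y_n)$ be the normalized standard Gaussian. For large $K$, put
$$k_+=\exp\big(-y_1^2/(2K^2)\big)\,e'',\qquad k_-=K\exp(-K^2y_1^2/2)\,e''.$$
They are Fourier transforms of each other in $y_1$. Thus $\beta_K=\langle k_\pm,e\rangle\gtrsim1$ is independent of the sign. Direct computation gives
$$\|\pi(X_\pm)k_\pm\|^2\lesssim K^{-1},\qquad\|\pi(X_\mp)k_\pm\|^2\lesssim K^3,\qquad\|\Lambda_\pi^ak_\pm\|^2\lesssim K^{1+2a}\quad(0\le a\le1).\tag{5.6}$$

**Separating them.** Choose $\psi_\pm\in\Gamma^0$ with $\psi_++\psi_-=1$. Outside the unit ball, let $\psi_-$ vanish on a conic neighbourhood of the $y_1$-axis, and let $\psi_+$ vanish on a conic neighbourhood of the dual axis.

The vectors $\psi_\mp^{\rm w}k_\pm$ are bounded in $\mathcal S$, uniformly in $K$. Indeed, $k_+$ is an integral of translates of $e$ by $s\in\mathbb R$ along the $y_1$-axis, against a uniformly bounded Gaussian weight. For large $s$, the symbol $\psi_-$ vanishes on a ball of radius comparable to $|s|$ around the centre of that translate. So $\psi_-^{\rm w}$ maps the translate to a vector that is $O(\langle s\rangle^{-N})$ in $\mathcal S$ for every $N$. The statement for $k_-$ follows by Fourier transformation in $y_1$.

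Fix linearly independent $e_j\in\mathcal S(\mathbb R^n)$, for $|j|\le M$. As $K\to\infty$, the vectors $k_+$ and $k_-$ converge in $\mathcal S'$ to $1\otimes e''$ and $\sqrt{2\pi}\,\delta\otimes e''$. These limits and the $e_j$ are linearly independent. Hence, for large $K$, the family $k_\pm,e_j$ has a biorthogonal family $k_\pm^*,e_j^*$ that is bounded in $\mathcal S$. Put
$$B_\pm=\psi_\pm^{\rm w}+\langle\cdot,k_\pm^*\rangle\psi_\mp^{\rm w}k_\pm-\langle\cdot,k_\mp^*\rangle\psi_\pm^{\rm w}k_\mp-\sum_j\langle\cdot,e_j^*\rangle\psi_\pm^{\rm w}e_j .$$
The Weyl symbols of $B_\pm$ are bounded in $\Gamma^0$, and
$$B_\pm k_\pm=k_\pm,\qquad B_\pm k_\mp=0,\qquad B_\pm e_j=0.$$

**The data.** Let $\tilde B_\pm\in S^{-1}$ be the lift of $B_\pm\Lambda_\pi^{-1}$. Let $b_j$ be the lift of $\langle\Lambda_\pi^{-1}\cdot\,,e_j^*\rangle e$.

Let $b$ be the lift of $\beta_K^{-1}\langle\cdot,e\rangle e$, with its scalar symbol multiplied by a fixed cutoff in $\lambda$. We choose this cutoff equal to $1$ at $\ell$ and supported where $\frac12\le\lambda([X_+,X_-])\le2$. Put
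$$P_\pm=b\tilde B_\pm,\qquad E_\pm=(X_\pm\tilde B_\pm)^*X_\pm\tilde B_\pm,\qquad V_\pm=(X_\mp\tilde B_\pm)^*X_\mp\tilde B_\pm,$$
$$r=K^{2-\theta/2},\qquad h=(\eta rK^2)^{-1},\qquad\mu=(hr)^{1/2}=\eta^{-1/2}K^{-1}.$$
These data satisfy the boundedness conditions of §5.2 as $K\to\infty$.

To check (5.3), decompose $L^2(G)$ by central frequency. On each fibre where $b\ne0$, the Stone–von Neumann theorem represents $X_\pm$ as $\partial_y$ and $X_\mp$ as $i\tau y$, with $\frac12\le|\tau|\le2$, acting on vector-valued functions of $y\in\mathbb R$. The operator $b(1+X_\mp)$ is bounded. So on that fibre
$$\|bv\|^2\lesssim\|\langle y\rangle^{-1}v\|^2\lesssim\sup_y\|v(y)\|^2\lesssim\|v'\|\,\|v\|\lesssim\|v'\|^{3/2}\|yv\|^{1/2}.$$
The last step is the uncertainty inequality $\|v\|^2\le2\|v'\|\,\|yv\|$. By Young's inequality and integration over the fibres,
$$\mu\|bv\|^2\le C_0\big(\|X_\pm v\|^2+\mu^4\|X_\mp v\|^2\big).$$
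Since $\mu^4=(hr)^2$, replacing $v$ by $\tilde B_\pm v$ gives (5.3). The constant $C_0$ is independent of $K$, $\eta$ and $M$.

**The test.** With $A=r\sqrt\mu$, put
$$u=\sum_\pm f_{\pm M}\otimes\Lambda_\pi k_\pm+A\sum_jf_j\otimes\Lambda_\pi e_j .$$
For large $K$, the identities (5.5) hold exactly, and $\Pi(\tilde B_\pm)u=f_{\pm M}\otimes k_\pm$. Thus $\langle\Pi(\mathcal C)u,u\rangle=0$ and $\|\Pi(P_+)u\|=1$. By (5.2) and (5.6),
$$\mathcal E(u)\le C_1\big(K^{-1}+(\eta hr)^2K^3\big)=2C_1\sqrt\eta\,\mu,$$
with $C_1$ independent of $\eta$ and $M$. Fix $\eta$ so that $8C_0C_1\sqrt\eta\le\frac12$.

By (5.6) again,
$$\|\Lambda_\pi^{-\theta/2}u\|^2\lesssim K^{3-\theta}+\mu r^2\lesssim K^{3-\theta}.$$
Inequality (5.4) therefore gives
$$K^{-1}\lesssim h^\theta K^{3-\theta}\approx K^{-\theta(4-\theta/2)+3-\theta}\qquad(K\to\infty).$$
Hence $\theta^2-10\theta+8\ge0$, that is, $\theta\le5-\sqrt{17}$. This completes the proof of (B). ∎
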